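\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\w}{\mathfrak w}
\newcommand{\rr}{\mathfrak r}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\z}{\mathfrak z}
\newcommand{\vv}{\mathfrak v}
\newcommand{\lf}{\mathfrak l}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The optimal exponent for closed orbits]{The optimal exponent in the equidistribution of closed orbits of semisimple groups.}
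\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded factor, the distance in the dual of $C^s$ between the measure on a periodic orbit of a semisimple group and the Haar measure of a congruence quotient, for all $s$ below a spectral threshold. We obtain the theorem of Einsiedler, Margulis and Venkatesh with the best possible exponent, $s$ divided by the codimension, with no condition on the centralizer and uniformly in the lattice. An example shows that the threshold cannot be removed, even for Lipschitz functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{General introduction.}
Let $\Gamma$ be a congruence lattice in a semisimple group $G$, and let $H\subset G$ be semisimple without compact factors. By the work of Ratner \cite{R} and of Mozes and Shah \cite{MS}, a large periodic $H$-orbit in $\Gamma\backslash G$ nearly fills a periodic orbit of a larger group. Einsiedler, Margulis and Venkatesh \cite{EMV} made this quantitative for $H$ with finite centralizer: for each large $V$, the orbit is equidistributed, with error $V^{-\delta}$, in some periodic orbit of volume at most $V$. In \cite{EMV}, and in its general extensions \cite{EMMV,W,ELMW}, the exponent $\delta$ is small and unspecified.

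There is an elementary limit on the rate. The $r$-neighbourhood of an orbit of volume $V$ and codimension $c$ has volume $O(Vr^c)$. So a $C^s$ function can distinguish this orbit from the whole space by an amount $V^{-s/c}$. We prove that, in a range of $s$, this obstruction, applied to all intermediate orbits, accounts for the entire error.

\subsection{The setting.}\label{setting}
Throughout:
\begin{enumerate}
\item $G$ is the identity component of $\mathbf G(\R)$ for a connected semisimple $\Q$-group $\mathbf G$, and $\Gamma$ is the intersection of $G$ with a congruence subgroup of $\mathbf G(\Q)$. We put $X=\Gamma\backslash G$.
\item $H$ is a nontrivial proper connected semisimple subgroup of $G$ without compact factors. Its centralizer is arbitrary.
\end{enumerate}
Fix an inner product on $\g=\mathrm{Lie}(G)$. It defines a Haar measure $\vol$ on every Lie subgroup. An orbit $Z=xS$ of a closed connected subgroup is \emph{periodic} if the stabilizer of $x$ is a lattice in $S$. It is then closed, and has a volume $\vol Z$ and an invariant probability measure $\mu_Z$. If $Y=xH$ is periodic, an \emph{intermediate orbit} is a periodic orbit $Z=xS$ with $S\supset H$. We write $\codim Z=\dim G-\dim S$.

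Write $s=i+\alpha$ with $i\geq0$ an integer and $0<\alpha\leq1$. Let $\|f\|_s$ be the least constant such that, for all unit vectors $v_1,v_2,\dots\in\g$,
\begin{itemize}
\item $|v_1\cdots v_jf|\leq\|f\|_s$ for $0\leq j\leq i$;
\item $F=v_1\cdots v_if$ satisfies $|F(x\exp v)-F(x)|\leq\|f\|_s|v|^\alpha$ for $|v|\leq1$.
\end{itemize}
Put
\[
d_s(\mu,\mu')=\sup\{|\mu(f)-\mu'(f)|:\|f\|_s\leq1\}.
\]
Thus $d_1$ is the bounded Lipschitz, or truncated Wasserstein, distance.

In \S\ref{threshold} we define a number $s_0=s_0(G,H)>0$. It is the ratio of the rate at which matrix coefficients of $H$ decay to the rate at which $\Ad(H)$ expands.

\begin{thm}\label{main}
Let $0<s<s_0$. There is a constant $C$, depending only on $s$, the real groups $G,H$ and the inner product, with the following property. For every $\Gamma$, every periodic $H$-orbit $Y\subset X$ and every $V\geq\vol X$, there is an intermediate orbit $Z$ with $\vol Z\leq V$ and
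\[
d_s(\mu_Y,\mu_Z)\leq C\Bigl(\frac V{\vol X}\Bigr)^{-\delta},\qquad \delta=\frac s{\dim G-\dim H}.
\]
More precisely, for every $\rho\in(0,1]$ there is an intermediate orbit $Z$ with
\begin{equation}\label{scaleform}
\vol Z\leq C\rho^{-\codim Z}\vol X,\qquad d_s(\mu_Y,\mu_Z)\leq C\rho^s.
\end{equation}
\end{thm}

For equidistribution in $X$ itself we find the exact order of the error for each orbit. Put
\[
\varrho(Y)=\min\Bigl\{1,\ \sup_{Z\neq X}\Bigl(\frac{\vol X}{\vol Z}\Bigr)^{1/\codim Z}\Bigr\},
\]
the supremum being over intermediate orbits, including $Y$.

\begin{thm}\label{exact}
For $0<s<s_0$ there is a constant $C$, with the same dependence, such that for all $\Gamma$ and $Y$,
\[
C^{-1}\varrho(Y)^s\leq d_s(\mu_Y,\mu_X)\leq C\varrho(Y)^s.
\]
The lower bound holds for all $s>0$.
\end{thm}

The threshold can be estimated explicitly.

\begin{prop}\label{range}
\begin{enumerate}
\item If no simple factor of $H$ has real rank one, then $s_0>1/\dim G$.
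\item For $H=\SO(a,b)^\circ\subset\SL_{a+b}(\R)$ with $a\geq b\geq3$, we have $s_0\geq\frac12\lfloor b/2\rfloor$.
\item For $H=\SL_n(\R)$ diagonal in $\SL_n(\R)^2$ with $n\geq3$, we have $s_0\geq\frac12\lfloor n/2\rfloor$.
\end{enumerate}
\end{prop}

One would like Theorem \ref{exact} to hold at least for $s=1$, for all $G$ and $H$. This is false.

\begin{prop}\label{counter}
The upper bound of Theorem \ref{exact} fails, with $\Gamma$ fixed,
\begin{enumerate}
\item for $s>n+1$, when $H=\SL_n(\R)$ is diagonal in $\SL_n(\R)^2$;
\item for $s>4/5$, when $H=\SL_2(\R)$ acts irreducibly in $\SL_4(\R)$.
\end{enumerate}
\end{prop}

Some comments are in order.
\begin{itemize}
\item The Sobolev norms of \cite{EMV} of large degree dominate $\|\cdot\|_s$. So the main theorem of \cite{EMV} holds with any $\delta<s_0/(\dim G-\dim H)$. In the situation of Proposition \ref{range}(1), one may take $\delta=(\dim G)^{-2}$. (Our connectedness assumption is harmless, since each component of $\Gamma\backslash\mathbf G(\R)$ is a congruence quotient of $G$.)
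\item The exponent in Theorem \ref{main} is best possible. If $H$ is a maximal connected subgroup and $V=\frac12\vol Y$, then necessarily $Z=X$, and Theorem \ref{exact} gives a matching lower bound.
\item For $H=\SO(a,b)^\circ$ with $a\geq b\geq6$ and $n=a+b$, we get
\[
d_1(\mu_Y,\mu_X)\asymp(\vol Y/\vol X)^{-2/((n-1)(n+2))}
\]
whenever $\vol Y\geq\vol X$.
\item For the diagonal $\SL_n$, Propositions \ref{range} and \ref{counter} locate the range of validity of Theorem \ref{exact} within a factor $4+O(1/n)$.
\end{itemize}

\subsection{Outline of the proof.}
Fix a scale $\rho$, and magnify $Y$ by $1/\rho$ around a random point. This gives a random measure on $\g$, whose law is $H$-invariant and inherits the spectral gap of $Y$. There are four steps.
\begin{enumerate}
\item \emph{Rigidity.} Any limit of such laws is ergodic. A shearing argument shows that, after slightly more magnification, the limit is Lebesgue measure on a subspace $\w$.
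\item \emph{Exactness.} So $Y$ looks locally like a thin slab. We magnify the slab again, by different factors along and across it. Rigidity in the new limit forces the thinnest possible slab to have thickness zero and to be a subalgebra $\s$.
\item \emph{Closing.} The corresponding orbit $Z$ is periodic, and $\mu_Y$ has bounded density in $Z$ at scale $\rho$ on at least half of $Y$.
\item \emph{Amplification.} Averaging over $H$ converts this density bound into the error $\rho^s$.
\end{enumerate}
Steps (1)--(3) are compactness arguments performed at the critical scale, so they lose only a constant. No Diophantine estimate and no nondivergence theorem is used.

\subsection{Organization of the paper.}
Step (1) is prepared in \S\ref{palm}. Notation is set up in \S\ref{notation}, and the spectral gap is treated in \S\ref{gap}. Steps (1) and (2) are carried out in \S\ref{blow}, and step (3) in \S\ref{closing}. The theorems are proved in \S\ref{final}, and Proposition \ref{counter} in \S\ref{examples}.

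\subsection{Connection to existing work.}
\subsubsection{Effective equidistribution.}
Wieser \cite{W} removed the centralizer assumption of \cite{EMV} for equidistribution in the ambient space. Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}, extending \cite{EMMV}, treated adelic periods and intermediate orbits in compact quotients. These results have unspecified exponents. Mohammadi \cite{Mo} computed an exponent for $\SO(2,1)\subset\SL_3(\R)$.

In special families, such as Hecke correspondences, spectral methods give sharp or nearly sharp results. See \cite{COU} for $L^2$ rates, \cite{JK} for covering exponents, and \cite{BuG} for the Wasserstein distance on the sphere. We know of no earlier determination of the rate for a general pair $(G,H)$.

\subsubsection{Borrowed ideas.}
The shearing argument of \S\ref{palm} is Ratner's \cite{R}, in the form given for semisimple groups in \cite{E} and \cite[\S2]{EMV}. The passage of a spectral gap to a limit comes from \cite{GW} and \cite[\S2]{EMV}. The use of a spectral gap to bound a covolume is also in \cite{EMV}.

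Laws of magnified measures and their Palm property are familiar in fractal geometry \cite{MP,Ho}. Turning a small-scale density bound into a rate by means of a spectral gap is an idea that appears in \cite{SX}, and in homogeneous dynamics in \cite{LMW}. Lemma \ref{nil} is a variant of classical arguments; compare \cite{BG}.

\subsection{Remarks on limitations.}
The exponents above are explicit, but $C$ comes from compactness, and our proof does not compute it. We do not determine the largest $s$ for which Theorem \ref{exact} holds, nor the best $\delta$ for $C^\infty$ functions. That problem is deep: for the diagonal $\SL_2$, the range $s<3/2$ would give the Ramanujan bound for Hecke eigenvalues of Maass forms.

\section{Measure classification for Palm measures.}\label{palm}

Fix a homomorphism from $J=\SL_2(\R)$ to $H$ that is nontrivial in each simple factor. Let $U=\{u_t\}$ be the image of the upper unipotent subgroup. By Moore's theorem \cite{Moore}, every ergodic probability preserving action of $H$ is ergodic for $U$.

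Let $Q$ be a simply connected nilpotent Lie group on which $H$ acts by automorphisms. Let $\M$ be the Polish space of Radon measures on $Q$, with the vague topology. Write $(v^{-1}\nu)(\Omega)=\nu(v\Omega)$. A probability measure $P$ on $\M$ is \emph{Palm} if it satisfies Mecke's identity
\begin{equation}\label{mecke}
\iint F(\nu,v)\,d\nu(v)\,dP(\nu)=\iint F(v^{-1}\nu,v^{-1})\,d\nu(v)\,dP(\nu)
\end{equation}
for all Borel $F\geq0$. Suppose that $\nu\neq0$ almost surely. Taking $F=1_\K(\nu)$ gives
\begin{equation}\label{null}
P(\K)=0\iff \nu\{v:v^{-1}\nu\in\K\}=0\ \text{ for $P$-almost every }\nu.
\end{equation}

\begin{prop}\label{rigid}
Let $P\neq\delta_0$ be Palm, $H$-invariant and ergodic. There are a connected $H$-stable subgroup $L\subset Q$ and a Haar measure $m_L$ on $L$ such that almost every $\nu$ is right $L$-invariant and satisfies $\nu|_L=m_L$.
\end{prop}

\subsection{The invariance group.}
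By ergodicity, $\nu\neq0$ almost surely. Let $L'$ be the set of $q\in Q$ such that $\nu\mapsto q^{-1}\nu$ preserves $P$. It is a closed $H$-stable subgroup. Let $L$ be its identity component, and let $\rr$ be an $H$-invariant complement to $\mathrm{Lie}(L)$.

For $q\in L'$, replace $\nu$ by $q^{-1}\nu$ on the right of \eqref{mecke} and change variables. The result is
\[
\iint F(v^{-1}\nu,v^{-1}q)\,d\nu(v)\,dP=\iint F(\nu,vq)\,d\nu(v)\,dP,
\]
by \eqref{mecke} again. Hence almost every $\nu$ is right $q$-invariant. Using a countable dense set of $q$, we see that almost every $\nu$ is right $L$-invariant.

\subsection{Nearby generic points.}
By the theorems of Birkhoff and Egorov, there is a set $\K$ with $P(\K)>0.99$ on which $\frac1T\int_0^T\delta_{u_t\nu}\,dt\to P$ uniformly, in a metric for weak convergence. We claim:
\begin{equation}\label{shear}
\text{if $r\in\rr$ is small enough and $\nu,\ \exp(-r)\nu\in\K$, then $r=0$.}
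\end{equation}
Suppose that $\nu_j$ and $r_j\to0$ are counterexamples. If $r_j$ is $U$-fixed, the two ergodic averages differ by translation by $\exp(-r_j)$. Then $\exp r_j\in L'$, which is impossible for large $j$.

So we may choose $T_j\to\infty$ such that the polynomial $p_j(\sigma)=u_{\sigma T_j}r_j$ has maximum norm $1$ on $[0,1]$. Along a subsequence, $p_j$ converges to a nonzero polynomial $p:[0,1]\to\rr$ with $p(0)=0$. Let $\sigma$ be uniformly distributed in $[0,1]$. By the choice of $\K$, the laws of both
\[
(\sigma,\,u_{\sigma T_j}\nu_j)\qquad\text{and}\qquad(\sigma,\,\exp(-p_j(\sigma))\,u_{\sigma T_j}\nu_j)
\]
converge to $d\sigma\times P$. Hence $\exp p(\sigma)\in L'$ for almost every $\sigma$. This gives nontrivial elements of $L'\cap\exp\rr$ arbitrarily near the identity, a contradiction.

\subsection{Conclusion of the proof.}
Let $O$ be a small ball about the identity in $L$. Let $\K'$ be the set of $\nu$ such that $l^{-1}\nu\in\K$ for more than $90\%$ of $l\in O$. Then $P(\K')>0$ by Fubini's theorem.

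For $v$ near the identity and $l'\in O$, write $vl'=l\exp r$ with $l\in L$ and $r\in\rr$. As $v\to e$, the map $l'\mapsto l$ tends to the identity in $C^1$, and $r\to0$. So if $\nu,v^{-1}\nu\in\K'$ and $v$ is small, we can choose $l'$ with both $l^{-1}\nu$ and $(vl')^{-1}\nu$ in $\K$. Then \eqref{shear} gives $r=0$, and so $v\in L$.

It follows that, for any $\nu$, the set $I(\nu)=\{v:v^{-1}\nu\in\K'\}$ lies in countably many cosets $vL$. Thus $(v^{-1}\nu)(L)>0$ for $\nu$-almost every $v\in I(\nu)$. Applying \eqref{null} to $\K'$ and then to $\{\nu:\nu(L)>0\}$, we find that $\nu(L)>0$ with positive probability.

Finally, $\nu|_L$ is a multiple of Haar measure. As $H$ is semisimple, it preserves Haar measure on $L$. So the multiple is an $H$-invariant function of $\nu$, and is therefore a positive constant. \qed

\section{Notation and first facts.}\label{notation}

\subsection{Constants and balls.}
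Implicit constants may depend on $G$, $H$, $s$ and the inner product. They never depend on $\Gamma$, the $\Q$-structure, the orbit or an intermediate group.

Let $B_r$ be the closed ball about $e$ for the left-invariant Riemannian metric on $G$. For a connected Lie subgroup $S$, not necessarily closed, let $B^S_r$ be the ball for its intrinsic metric.

Scaling the inner product affects \eqref{scaleform} and Theorem \ref{exact} only through the constants. We may thus assume that $\exp$ is injective, with differential close to an isometry, on the ball of radius $10$. Local estimates in $S$ are then uniform in $S$. For example, $\vol B_r^S\asymp r^{\dim S}$ for $r\leq5$.

\subsection{Lifted measures.}
For a finite measure $\sigma$ on $X$ and $x\in X$, define a Radon measure $\sigma_x$ on $G$ by
\[
\sigma_x(F)=\int\sum_{q\in G:\ xq=y}F(q)\,d\sigma(y).
\]
Since multiplicities are counted, no injectivity radius will enter. We have $\sigma_{xq}=q^{-1}\sigma_x$. Unfolding gives
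\begin{equation}\label{unfold}
\int_XF(x)\,\sigma_x(\Omega)\,d\vol(x)=\int\!\!\int_\Omega F(yq^{-1})\,dq\,d\sigma(y).
\end{equation}
If $\sigma$ is carried by a periodic orbit $Z$ of $S$, then \eqref{unfold} also holds with $Z$ in place of $X$, for $\Omega\subset S$ and Haar measure on $S$.

We write $\mu=\mu_Y$, and $\mu|_E$ for its restriction to $E\subset Y$. The measure $\mu_x$ is a sum of Haar measures on countably many cosets $qH$. Hence $\mu_{xh}$ is the image of $\mu_x$ under $q\mapsto h^{-1}qh$. We also have the mass transport identity
\begin{equation}\label{mtp}
\iint F(x,q)\,d\mu_x(q)\,d\mu(x)=\iint F(xq,q^{-1})\,d\mu_x(q)\,d\mu(x),
\end{equation}
because both sides equal $\iint\sum_{xq=y}F(x,q)\,d\mu(x)\,d\mu(y)$.

\begin{lem}\label{doubling}
For $0<r\leq R\leq5$,
\[
\int\frac{\mu_x(B_R)}{\mu_x(B_r)}\,d\mu(x)\ll(R/r)^{\dim G}.
\]
\end{lem}

\begin{proof}
By \eqref{mtp}, the integral equals $\int\int_{B_R}\mu_x(qB_r)^{-1}\,d\mu_x(q)\,d\mu(x)$. Cover $B_R$ by $O((R/r)^{\dim G})$ balls of radius $r/2$. Such a ball lies in $qB_r$ for each of its points $q$, so it contributes at most $1$ to the inner integral.
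\end{proof}

\subsection{Rationality.}\label{rational}
We use two standard facts. Let $x=\Gamma g$, and let $M\subset G$ be connected with perfect Lie algebra $\m$. Then $M$ is the identity component of a real algebraic group with unipotent radical. If $\Ad(g)\m$ is rational, then $xM$ is periodic \cite{BH}. Conversely, if $xM$ is periodic and $M$ is generated by one-parameter unipotent subgroups, then $\Ad(g)\m$ is rational, by the density theorem \cite{D}.

\section{The spectral gap.}\label{gap}

\subsection{The threshold.}\label{threshold}
Call a connected subgroup $M\supset H$ of $G$ \emph{$H$-generated} if no proper ideal of $\m$ contains $\h$. Such an $M$ is perfect and is generated by conjugates of $H$.

The normal closure of $H$ in any connected $S\supset H$ is $H$-generated. Indeed, $\s=\s^H\oplus[\h,\s]$, so the subalgebra generated by $[\h,\s]$ is an ideal of $\s$. It is therefore the ideal $\m$ generated by $\h$, and $[\h,\s]=[\h,\m]$.

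For a compactly supported probability measure $\theta$ on $H$, put
\[
\Theta f(z)=\int f(zh)\,d\theta(h),\qquad \lambda(\theta)=\max_{h\in\supp\theta}\|\Ad h^{\pm1}\|.
\]
Let $\kappa(\theta)$ be the supremum of the norms of $\Theta$ on the spaces $L_0^2(zM)$ of functions of mean zero. Here $M$ runs over $H$-generated subgroups, and $zM$ over periodic orbits in all congruence quotients of $G$. Define
\[
s_0=\sup\{\sigma:\ \kappa(\theta)<\lambda(\theta)^{-\sigma}\text{ for some }\theta\}.
\]

We need property $(\tau)$, completed by Clozel \cite{C}, in the form stated in \cite[\S6]{EMV}. Let $\mathbf L$ be absolutely almost simple and simply connected over a number field $F$, and let $v$ be an archimedean place with $\mathbf L(F_v)$ noncompact. Then some tensor power of $L_0^2(\mathbf L(F)\backslash\mathbf L(\mathbb A_F))$ is tempered for $\mathbf L(F_v)$, and the power depends only on the real group $\mathbf L(F_v)$. Let $n_G$ be a power that works for all such real groups of dimension at most $\dim G$.

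\begin{prop}\label{positive}
We have $s_0>1/(2n_G\dim G)$.
\end{prop}

The unipotent radical of $M$ is handled by the next lemma.

\begin{lem}\label{nil}
Let $M=LN$ be $H$-generated, with unipotent radical $N$ and Levi subgroup $L\supset H$. If $\pi$ is an irreducible unitary representation of $M$ that is nontrivial on $N$, then $\pi\otimes\bar\pi$ is tempered for $J$.
\end{lem}

\begin{proof}
First let $\vv$ be a nontrivial irreducible $L$-module. We show that a unitary representation of $L\ltimes\vv$ without $\vv$-fixed vectors is tempered for $J$.

Its spectral measure on $\vv^*\setminus\{0\}$ is $L$-quasi-invariant. The conjugates of $J$ generate $L$. So for $\xi\neq0$, the set of $l\in L$ with $l\xi$ fixed by $J$ is a proper analytic subset. By Fubini's theorem, the $J$-fixed characters form a null set. All other characters have locally closed $J$-orbits and amenable stabilizers. By Mackey's imprimitivity theorem, the restriction to $J$ is a direct integral of representations induced from amenable subgroups. Hence it is tempered.

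Now divide $N$ by the connected kernel of $\pi|_N$. Since $M$ is perfect, $\n\neq0$ is generated by nontrivial irreducible $L$-submodules. Let $\z_1\subset\z_2$ be the first two terms of its upper central series.

If $\z_1$ contains a nontrivial irreducible submodule $\vv$, then $\exp\vv$ is normal in $M$ and acts nontrivially. So it has no fixed vectors, and $\pi$ itself is tempered for $J$.

Otherwise $\z_1$ is central in $\m$, and acts by a character that is nontrivial on every line of $\z_1$. We claim that $L$ acts nontrivially on $\z_2$. If not, then for $w\in\z_2$ the equivariant map $\ad w:\n\to\z_1$ would kill the generators. This gives $\z_2=\z_1$, so $\n=\z_1$ is a trivial module, which is absurd.

Choose a nontrivial irreducible $\vv\subset\z_2$. For $0\neq w\in\vv$ there is $w'\in\n$ with $0\neq[w,w']\in\z_1$. By the Stone--von Neumann theorem, $\exp(\R w)$ has Lebesgue spectrum in $\pi$, and hence in $\pi\otimes\bar\pi$. As $\z_1$ acts trivially on $\pi\otimes\bar\pi$, the first part of the proof applies to $L\ltimes(\vv+\z_1)/\z_1$.
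\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
Let $\theta_t$ be the bi-$\SO(2)$-invariant probability measure on the double coset of $\mathrm{diag}(e^t,e^{-t})$ in $J$, pushed forward to $H$. Then $\lambda(\theta_t)\ll e^{t(\dim G-1)}$. In tempered representations of $J$, this measure has norm $O((1+t)e^{-t})$. If $(\pi\otimes\bar\pi)^{\otimes n_G}$ is tempered for $J$, then Jensen's inequality, applied to matrix coefficients, gives
\begin{equation}\label{decay}
\|\pi(\theta_t)\|\ll\bigl((1+t)e^{-t}\bigr)^{1/(2n_G)}.
\end{equation}
It suffices to prove \eqref{decay} for $\pi=L_0^2(zM)$. On the orthogonal complement of the $N$-invariant functions, it follows from Lemma \ref{nil} by disintegration.

For the $N$-invariant functions, conjugate $M$ to a $\Q$-group (\S\ref{rational}). A rational Levi subgroup meets $\Gamma$ in a congruence subgroup. Write its simply connected cover as $\prod_j\mathrm{Res}_{F_j/\Q}\mathbf L_j$. The $N$-invariant functions pull back to a product of congruence quotients $X_j$ of the groups $\mathbf L_j(F_j\otimes\R)$. The group $J$ maps nontrivially to every real simple factor, since $M$ is $H$-generated.

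By strong approximation and property $(\tau)$, $L_0^2(X_j)^{\otimes n_G}$ is tempered for a real simple factor. It is then tempered for $J$, because temperedness survives restriction and tensoring with any unitary representation. Finally, $L^2_0(\prod X_j)$ is a sum of tensor products, each having some $L_0^2(X_j)$ as a factor. This proves \eqref{decay}.
\end{proof}

\subsection{Proof of Proposition \ref{range}.}
We use Oh's theorem \cite[Theorem 1.1]{Oh}. Let $H$ be simple of real rank at least $2$, with maximal compact subgroup $K$. Let $\mathcal O$ be a strongly orthogonal set of positive non-multipliable restricted roots, and let $A$ lie in the closed positive chamber. In any unitary representation without invariant vectors, the matrix coefficients of $K$-fixed unit vectors at $\exp(tA)$ are
\[
O_\epsilon\Bigl(\exp\Bigl(-\bigl(\tfrac12-\epsilon\bigr)t\sum_{\beta\in\mathcal O}\beta(A)\Bigr)\Bigr).
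\]
Take for $\theta$ the bi-$K$-invariant measure on $K\exp(tA)K$, and let $t\to\infty$. We obtain
\[
s_0\geq\frac1{2\lambda_A}\sum_{\beta\in\mathcal O}\beta(A),
\]
where $\lambda_A$ is the spectral radius of $\ad A$ on $\g$.

For (1), take the highest root and its coroot $A$. Then $\beta(A)=2$ and $\lambda_A\leq\dim G-1$, as $A$ belongs to an $\mathfrak{sl}_2$-triple. If $H$ has several factors, use the product of these measures and the sum of the coroots.

For (2), take $A=(\frac12,\dots,\frac12)$ and the roots $e_{2j-1}+e_{2j}$ with $j\leq b/2$. For (3), take $A$ with two eigenvalues differing by $1$, the larger of multiplicity $\lfloor n/2\rfloor$, and the roots $e_j-e_{n+1-j}$ with $j\leq n/2$. In both cases $\lambda_A=1$ and each $\beta(A)=1$. \qed

\medskip
From now on we fix $s<\sigma<s_0$, a measure $\theta$, and numbers $\kappa\geq\kappa(\theta)$ and $\lambda>\lambda(\theta)$ with $\kappa\leq\lambda^{-\sigma}<1$.

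\section{Magnification of periodic orbits.}\label{blow}

In this section $Y_n$ is a sequence of periodic $H$-orbits, in congruence quotients that may vary. The point $x\in Y_n$ is random, with law $\mu=\mu_{Y_n}$.

\begin{prop}\label{leaf}
Let $\rho_n\in(0,1]$ and $K_n\to\infty$. Along a subsequence there are
\begin{itemize}
\item scales $r_n\to0$ with $\rho_n/K_n\leq r_n\leq\rho_n$, and numbers $d_n>0$;
\item connected Lie subgroups $S_n\supset H$ of a fixed dimension $k$, whose Lie algebras $\s_n$ converge to a subspace $\w$,
\end{itemize}
with the following property. Restrict $(d_nr_n^k)^{-1}\mu_x$ either to $B_1$ or to $B_1^{S_n}$, and push it forward by $r_n^{-1}\log$. In both cases the result converges in probability to Lebesgue measure on $\w$.
\end{prop}

We shall three times divide $\rho_n$ by a sequence that tends to infinity as slowly as we please, keeping the same notation. The total factor can be kept below $K_n$. The first such division allows us to assume that $\rho_n\to0$.

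\subsection{Limits.}\label{limits}
Let $D_n:\g\to\g$ be $H$-equivariant linear isomorphisms with $\|D_n\|\to0$. Assume that the local group laws
\[
v*_nv'=D_n^{-1}\log(\exp D_nv\,\exp D_nv')
\]
converge locally uniformly to the law of a nilpotent group $Q$, in exponential coordinates. Given $m_n>0$, let $\nu_{n,x}$ be the image of $m_n^{-1}\mu_x|_{B_1}$ under $D_n^{-1}\log$.

\begin{lem}\label{limit}
Suppose that $\nu_{n,x}(\Omega)$ is bounded in probability for each compact $\Omega$. Then the laws of $\nu_{n,x}$ converge along a subsequence, and the limit $P$ is Palm, $H$-invariant and ergodic.
\end{lem}

\begin{proof}
The hypothesis is tightness in $\M$. Let $\Phi(\nu)$ be a bounded continuous function of finitely many integrals of functions in $C_c(Q)$. For $h$ in a compact set and $n$ large, $\Phi(\nu_{n,xh})=\Phi(h^{-1}\nu_{n,x})$. So $P$ is $H$-invariant, and the spectral gap on $Y_n$ passes to the limit:
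\[
\Bigl\|\int\Phi(h^{-1}\,\cdot)\,d\theta(h)-P(\Phi)\Bigr\|_{L^2(P)}\leq\kappa\|\Phi\|_{L^2(P)}.
\]
Such $\Phi$ are dense in $L^2(P)$, so $P$ is ergodic.

To prove \eqref{mecke}, take $F(\nu,v)=f(v)\Phi(\nu)\chi(\nu(\psi))$. Here $f,\psi\in C_c(Q)$ and $\chi\in C_c(\R)$, with $\psi\geq0$ and $\psi\geq1$ near $\supp f\cup(\supp f)(\supp f)^{-1}$. By \eqref{mtp}, the identity holds for the law of $\nu_{n,x}$ and the product $*_n$, once $n$ is large. The factor $\chi$ makes the inner integrals on both sides uniformly bounded. They converge along any convergent sequence of measures. So the identity passes to the limit. Letting $\chi\uparrow1$ and applying a monotone class argument gives \eqref{mecke} in general.
\end{proof}

\subsection{The first magnification.}
Put $F(x)=\log\mu_x(B_{\rho_n})$, and let $\log m_n$ be a median of $F$. For $h^{\pm1}\in\supp\theta$ we have $\mu_{xh}(B_{\rho_n})\leq\mu_x(B_{\lambda\rho_n})$. By Lemma \ref{doubling} and the invariance of $\mu$, the function $\exp|F(xh)-F(x)|$ has bounded mean.

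Hence every truncation $F'$ of $F$ satisfies $\|F'-\Theta F'\|_2\ll1$. The spectral gap bounds its variance, and it follows that $\|F-\log m_n\|_2\ll1$. Together with Lemma \ref{doubling}, this verifies the hypothesis of Lemma \ref{limit} for $D_n=\rho_n\,\mathrm{Id}$ and $Q=(\g,+)$. Also $P\neq\delta_0$, by the choice of the median.

Proposition \ref{rigid} gives an $H$-invariant subspace $\w$, of dimension $k$ say, and a Haar measure $m$ on it. Almost surely $\nu=m\times\bar\nu$, where $\bar\nu$ is a Radon measure on $\g/\w$ with an atom of mass $1$ at $0$. Dilate $\nu$ by $1/\epsilon$ and divide it by $\epsilon^k$. As $\epsilon\to0$ the result tends to $m$.

By a diagonal argument, we may divide $\rho_n$ by a slowly growing sequence and change $m_n$ so that
\begin{equation}\label{flat}
m_n^{-1}(\rho_n^{-1}\log)_*(\mu_x|_{B_1})\longrightarrow m\quad\text{in probability.}
\end{equation}
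We normalize $m_n$ so that the unit ball of $\w$ has $m$-measure $1$.

\subsection{The thinnest slab.}
Fix an $H$-invariant complement $\rr$ to $\w$. The letters $w$ and $z$ will denote vectors of $\w$ and $\rr$. For an $H$-equivariant linear map $A:\w\to\rr$ and $\tau\geq0$, put
\[
\Sigma_n(A,\tau)=\exp\bigl(\rho_n\{w+z:|w|\leq1,\ |z-Aw|\leq\tau\}\bigr).
\]
Let $b_A(w,w')$ be the projection of $[w+Aw,w'+Aw']$ to $\rr$ along the graph of $A$. The graph is a subalgebra exactly when $b_A=0$.

Fix $p\in[0.9,1)$. Call $(A,\tau)$ \emph{admissible} if $\|A\|\leq1$, $\tau\leq1$, and
\begin{equation}\label{adm}
\rho_n\|b_A\|\leq\tau,\qquad\int\min\{1,\,m_n^{-1}\mu_x(\Sigma_n(A,\tau))\}\,d\mu(x)\geq p.
\end{equation}
The integral is upper semicontinuous in $(A,\tau)$, so the admissible pairs form a compact set. By \eqref{flat}, each pair $(0,\tau)$ with $0<\tau\leq1$ is admissible for large $n$.

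Let $(A_n,\tau_n)$ be admissible with $\tau_n$ minimal. Then $\tau_n\to0$. Also $A_n\to0$, since by \eqref{flat} any limit of $A_n$ vanishes on a set of positive $m$-measure.

\begin{lem}\label{zero}
We have $\tau_n=0$ for all large $n$.
\end{lem}

\begin{proof}
Suppose that $\tau_n>0$ along a subsequence, and put
\[
D_n(w+z)=\rho_n(w+A_nw+\tau_nz).
\]

\emph{The limit group.} The bracket $[v,v']_n=D_n^{-1}[D_nv,D_nv']$ satisfies
\[
[w+z,w'+z']_n=\rho_n\tau_n^{-1}b_{A_n}(w,w')+O(\rho_n)
\]
as a bilinear map. By \eqref{adm}, the first term has norm at most $1$, so we may assume that it converges to some $b:\w\times\w\to\rr$.

For the norm $|w|+\rho_n^{1/3}|z|$, the bracket $[\,,]_n$ has norm $O(\rho_n^{1/3})$. On compact sets, the terms of the Campbell--Hausdorff series with two or more brackets therefore sum to $O(\rho_n^{2/3})$ in this norm. That is $O(\rho_n^{1/3})$ in the original norm. So $*_n$ converges to the law of the nilpotent group $Q$ with bracket $b$, in which $\rr$ is central.

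\emph{The limit measure.} By \eqref{flat}, Lemma \ref{limit} applies with the same $m_n$. Moreover, for the limit $P$, the projection of almost every $\nu$ to $\w$ is at most $m$. By \eqref{adm} and upper semicontinuity,
\begin{equation}\label{mass}
\int\nu\{|w|\leq1,\ |z|\leq1\}\,dP\geq p.
\end{equation}
Let $L=\exp\lf$ be given by Proposition \ref{rigid}. Its Haar measure projects to a measure dominated by $m$. So $\lf$ maps bijectively to $\w$; that is, it is the graph of an equivariant map $A_\infty:\w\to\rr$. As $\lf$ is a subalgebra, $b$ takes values in $\lf\cap\rr=0$. Thus $Q$ is abelian.

Let $\tilde m$ be the lift of $m$ to $\lf$. Then $\nu=\tilde m\times\bar\nu$, with $\bar\nu$ a measure of mass at most $1$ on $\rr$. The finite measure $\int\bar\nu\,dP$ is $U$-invariant. By Poincar\'e recurrence it is carried by the $U$-fixed vectors. So almost every $\nu$ is fixed by $U$, and by ergodicity $P$ is a point mass.

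By \eqref{null}, the finite measure $\bar\nu$ is now invariant under translation by $\bar\nu$-almost every vector. It is therefore concentrated at $0$. In view of \eqref{mass},
\[
\nu_{n,x}\longrightarrow c\,\tilde m\quad\text{in probability, with }c\geq0.9.
\]

\emph{A thinner slab.} Choose $T\geq2$ with $(T+4)^k<1.5\,T^k$, and put
\[
\Omega=\{w+z:|w|\leq T,\ |z-A_\infty w|\leq1/6\},\qquad\Omega_n=\exp D_n\Omega.
\]
For large $n$ we have $\Omega_n\subset B_{(T+1)\rho_n}$. Call $x\in Y_n$ \emph{good} if
\[
\mu_x(\Omega_n)>0.8\,T^km_n,\qquad\mu_x(B_{(T+4)\rho_n})<1.6\,T^km_n.
\]
The good points have measure $1-o(1)$.

Let $q\in\Sigma_n(0,1)\subset B_{3\rho_n}$, and suppose that $x$ and $xq$ are good. Then $\Omega_n$ and $q\Omega_n$ each carry more than half of the $\mu_x$-mass of $B_{(T+4)\rho_n}$, so they meet. Hence $q=\exp D_n(v*_n(-v'))$ with $v,v'\in\Omega$. Since $v*_n(-v')=v-v'+o(1)$, we obtain
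\[
q\in\Sigma_n(A_n',\tau_n/2),\qquad\text{where }A_n'=A_n+\tau_nA_\infty.
\]

It remains to discard the $q$ for which $xq$ is not good. By \eqref{mtp},
\begin{multline*}
\int_{x\text{ good}}\mu_x\{q\in B_{3\rho_n}:xq\text{ not good}\}\,d\mu(x)\\
=\int_{y\text{ not good}}\mu_y\{q\in B_{3\rho_n}:yq\text{ good}\}\,d\mu(y).
\end{multline*}
If $yq$ is good for some $q\in B_{3\rho_n}$, then $\mu_y(B_{3\rho_n})\leq\mu_{yq}(B_{6\rho_n})<1.6\,T^km_n$. So the right side is $o(m_n)$. By \eqref{flat}, $m_n^{-1}\mu_x(\Sigma_n(0,1))\to1$ in probability. Thus the integral in \eqref{adm} for the pair $(A_n',\tau_n/2)$ tends to $1$.

Finally, $\rho_n\tau_n^{-1}b_{A_n'}(w,w')$ is the projection of $[w+A_\infty w,w'+A_\infty w']_n$ to $\rr$ along $\lf$. This tends to $0$, because $Q$ is abelian. So $(A_n',\tau_n/2)$ is admissible for large $n$, contrary to minimality.
\end{proof}

\subsection{Proof of Proposition \ref{leaf}.}
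Apply Lemma \ref{zero} with $p$ tending slowly to $1$. We obtain maps $A_n\to0$, whose graphs $\s_n$ are subalgebras, such that $m_n^{-1}\mu_x(\Sigma_n(A_n,0))\to1$ in probability. By \eqref{flat}, the rest of $\Sigma_n(0,1)$ has mass $o(m_n)$ in probability.

The set $\Sigma_n(0,1)$ contains a ball of radius $\gg\rho_n$. A last division of $\rho_n$ by a slowly growing sequence therefore gives scales $r_n$ with both of the required limits, where $S_n$ is the connected group with Lie algebra $\s_n$.

Since $\mu_x(S_n)>0$ for some $x$, the group $S_n$ meets some coset $qH$ in a set of positive Haar measure. So $S_n\cap H$ has positive measure in $H$, and $H\subset S_n$. \qed

\section{A closing lemma without loss.}\label{closing}

\begin{prop}\label{key}
There is a constant $C_0$ with the following property. For every $\Gamma$, every periodic $Y=xH$ and every $\rho\in(0,1]$, there is an intermediate orbit $Z=xS$ such that, with $M$ the normal closure of $H$ in $S$:
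\begin{enumerate}
\item $xM$ is periodic and $Z=xM\cdot B^S_{\rho}$;
\item there is $E\subset Y$ with $\mu(E)\geq\frac12$ and
\[
\mu_y(B_\rho)\leq C_0\,\frac{\rho^{\dim S}}{\vol Z}\qquad(y\in E).
\]
\end{enumerate}
\end{prop}

Suppose that $(Y_n,\rho_n)$ is a counterexample with $C_0=n$. Apply Proposition \ref{leaf} with $K_n=\log n$. Choose sets $E_n\subset Y_n$, of measure $1-o(1)$, on which the convergence there is uniform.

We take $n$ large and drop it from the notation. The assertions do not depend on the base point in $Y$, so we take $x\in E$. Let $\Lambda$ be the stabilizer of $x$ in $S$.

\subsection{The orbit is periodic.}
The restriction of $\mu_x$ to $S$ is carried by $\Lambda H$. Hence $\Lambda H$ is $o(r)$-dense in $B_r^S$.

Let $\m\subset\s$ be the subalgebra generated by the $\Ad(\gamma)\h$ with $\gamma\in\Lambda$, and let $M$ be the corresponding connected group. The algebra $\m$ is perfect. Two applications of \S\ref{rational} show that $xM$ is periodic.

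We claim that $M$ is normal in $S$. Let $\mathrm{pr}:\s\to\s/\m$ be the projection. Let $\beta$ be the maximum of $\|\mathrm{pr}\circ\ad v|_\m\|$ over unit vectors $v\in\s$, attained at $v_0$. Write $\ad v$ in block form for $\m\oplus\m^\perp$ and exponentiate. This gives
\[
\mathrm{pr}\circ\Ad(\exp v)|_\m=\mathrm{pr}\circ\ad v|_\m+O(\beta|v|^2)\qquad(|v|\leq1).
\]
Choose $v=\frac r2v_0+o(r)$ with $\exp v\in\Lambda H$. The left side vanishes, since $\Lambda H$ normalizes $M$. The right side has norm at least $(\frac12-o(1))\beta r$. So $\beta=0$, and $M$ is the normal closure of $H$ in $S$.

We have $B_r^S\subset\Lambda MB^S_{r/10}$. Thus $\Lambda MB^S_{r/10}$ is stable under right multiplication by $B^S_{r/2}$, and so equals $S$. Therefore
\begin{equation}\label{cocompact}
Z:=xS=xM\cdot B^S_{r/10}.
\end{equation}
In particular $Z$ is closed. The closure of $S$ preserves $Z$, so it lies in countably many cosets of $S$. Hence $S$ is closed.

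The group $\Lambda M=\{q\in S:xq\in xM\}$ is closed in $S$. Its image in $S/M$ is closed and countable, hence discrete. It is also cocompact, so it is a lattice. The translate $\mu_{xM}\cdot q$ depends only on the coset $\Lambda Mq$. Integrating over $\Lambda M\backslash S$ gives an $S$-invariant probability measure on $Z$. So $Z$ is periodic, and (1) holds.

\subsection{Averages along $M$.}\label{averages}
For a function $f$ on $Z$, put $\bar f(z)=\mu_{zM}(f)$. Since $M$ is normal, each $zM$ is periodic, and $f\mapsto\bar f$ commutes with translation by $S$. It is the orthogonal projection onto the $M$-invariant functions. By \S\ref{threshold}, applied on each $zM$,
\begin{equation}\label{relgap}
\|\Theta f\|_{L^2(Z)}\leq\kappa\|f\|_{L^2(Z)}\qquad\text{if }\bar f=0.
\end{equation}
These remarks apply to any intermediate orbit satisfying (1).

\subsection{The volume of the orbit.}
We show that $d\ll1/\vol Z$, where $d=d_n$. Integrals and norms on $Z$ are here taken with respect to $\vol$.

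For a finite measure $\omega$ on $Z$ and $\eta\in C_c(S)$, the convolution $\omega*\eta$ has density
\[
(\omega*\eta)(yq)=\int_S\eta(q'^{-1}q)\,d\omega_y(q').
\]
Let $\eta$ be the probability density on $B_r^S$ obtained by rescaling a fixed radial bump function. Put $\eta_h(q)=\eta(hqh^{-1})$. By Proposition \ref{leaf},
\begin{equation}\label{constant}
\mu*\eta_h=(1+o(1))\,d\quad\text{on }E\cdot B_r^S,
\end{equation}
uniformly for $h\in\supp\theta\cup\{e\}$.

Put $\varphi=\mu|_E*\eta$. It vanishes outside $E\cdot B_r^S$, has integral $1-o(1)$, and is at most $(1+o(1))d$. So $\|\varphi\|_2^2\leq(1+o(1))d$. Also $\varphi(\,\cdot\,h^{-1})=\mu|_{Eh}*\eta_h$. By \eqref{constant},
\[
\langle\varphi,\varphi(\,\cdot\,h^{-1})\rangle\geq\langle\varphi,\mu*\eta_h\rangle-\|\varphi\|_\infty\,\mu(Y\setminus Eh)=(1-o(1))d.
\]
Integrating against $\theta$ and using \eqref{relgap}, we get
\[
(1-o(1))d\leq\langle\Theta\varphi,\varphi\rangle\leq\|\bar\varphi\|_2^2+\kappa\|\varphi\|_2^2.
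\]
Hence $d\ll\|\bar\varphi\|_2^2\leq\|\bar\varphi\|_\infty$.

Now $\bar\varphi\leq\overline{\mu*\eta}=\mu_{xM}*\eta$. Let $\eta'$ be a continuous probability density on $B_{3r}^S$ that is $\gg r^{-k}$ on $B_{2r}^S$. For $q,q'\in B^S_{r/10}$ we have $qB^S_r\subset q'B^S_{2r}$, and therefore
\[
(\mu_{xM}*\eta)(xq)\ll(\mu_{xM}*\eta')(xq').
\]
Both functions are $M$-invariant. By \eqref{cocompact}, the supremum of the first is thus bounded by a multiple of the infimum of the second. That infimum is at most the mean value $1/\vol Z$. So $d\ll1/\vol Z$.

\subsection{Conclusion of the proof.}
For $y\in E$ we now have $\mu_y(B_r)\ll dr^k\ll r^k/\vol Z$. By Lemma \ref{doubling} and Markov's inequality,
\[
\mu_y(B_\rho)\ll(\log n)^{\dim G}\,\rho^k/\vol Z
\]
on a subset of $E$ of measure at least $\frac12$. For large $n$ this gives (2) with $C_0=n$, a contradiction. \qed

\section{Proof of Theorems \ref{main} and \ref{exact}.}\label{final}

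Fix $\rho\in(0,1]$. Let $Z,S,M,E$ be as in Proposition \ref{key}, and put $k=\dim S$. If $zq\in E$ for some $q\in B_{\rho/2}$, then $\mu_z(B_{\rho/2})\leq\mu_{zq}(B_\rho)$. Hence
\begin{equation}\label{frostman}
(\mu|_E)_z(B_{\rho/2})\leq C_0\,\rho^k/\vol Z\qquad\text{for every }z\in X.
\end{equation}
Integrating over $X$ by \eqref{unfold} gives $\frac12\vol B_{\rho/2}\leq C_0\rho^k\vol X/\vol Z$. This is the first inequality of \eqref{scaleform}.

For the second, let $\|f\|_s\leq1$. We restrict $f$ to $Z$, and from now on differentiate only along $\s$.

\subsection{The $M$-invariant part.}
We have $\|\bar f\|_s\leq1$, and the derivatives of $\bar f$ are $M$-invariant. By Proposition \ref{key}(1), each of them takes all its values on $xB_\rho^S$.

Write $s=i+\alpha$ as in \S\ref{setting}. The derivatives of order $i$ have oscillation $O(\rho^\alpha)$. A derivative of positive order has mean zero on $Z$, so it is bounded by its oscillation. By descending induction, the derivatives of order $j$ have oscillation $O(\rho^{s-j})$. For $j=0$ this gives
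\[
\bar f=\mu_Z(f)+O(\rho^s).
\]
Replacing $f$ by $(f-\bar f)/2$, it remains to show that $|\mu(f)|\ll\rho^s$ when $\bar f=0$.

\subsection{Smoothing.}
Choose $\epsilon>0$ with $\sigma(1-\epsilon)>s$, and then an integer $N$ with $\epsilon N>s$. Let $\chi$ be a smooth function on $\s$, supported in $|v|\leq\frac12$, with integral $1$ and with vanishing moments of orders $1,\dots,N-1$. Put
\[
P_rF(z)=\int F(z\exp rv)\chi(v)\,dv,\qquad[F]_N=\sup_{|v|=1}\|v^NF\|_\infty.
\]
For $r\leq1$ we have
\begin{equation}\label{smooth}
\|F-P_rF\|_\infty\ll r^N[F]_N,\qquad\|f-P_rf\|_\infty\ll r^s,\qquad[P_rf]_N\ll r^{s-N}.
\end{equation}
The first two bounds follow from Taylor's formula along one-parameter subgroups. For the third, write $f(z\exp v)$ as its Taylor polynomial of degree $i$ plus a remainder $O(|v|^s)$. The polynomial contributes $O(1)$. For the remainder, put the $N$ derivatives on the kernel, which gives $O(r^{s-N})$.

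Let $r_j=2^j\rho$ for $0\leq j\leq j_0$, where $r_{j_0}\in(\frac12,1]$. Put $f_j=P_{r_j}f-P_{r_{j+1}}f$ for $j<j_0$, and $f_{j_0}=P_{r_{j_0}}f$. Then
\[
f=\sum_jf_j+O(\rho^s),\qquad\bar f_j=0,\qquad\|f_j\|_\infty\ll r_j^s,\qquad[f_j]_N\ll r_j^{s-N}.
\]

\subsection{Amplification.}
Fix $j$. Let $t\geq0$ be the largest integer with $\lambda^t\leq2^{j(1-\epsilon)}$, and put $F=\Theta^tf_j$. Then $\kappa^t\ll2^{-j\sigma(1-\epsilon)}$. The spectral gap on $Y$ gives
\[
\mu(E)\mu(f_j)=\int_EF\,d\mu+O(\kappa^tr_j^s).
\]
Since $[F]_N\leq\lambda^{tN}[f_j]_N$, the first bound of \eqref{smooth} gives
\[
\|F-P_\rho F\|_\infty\ll(\rho\lambda^t/r_j)^Nr_j^s\leq2^{-j\epsilon N}r_j^s.
\]
Finally, by \eqref{unfold} on $Z$, then \eqref{frostman}, and then \eqref{relgap},
\begin{align*}
\Bigl|\int_EP_\rho F\,d\mu\Bigr|&\ll\rho^{-k}\int_Z|F(z)|\,(\mu|_E)_z(B^S_{\rho/2})\,d\vol(z)\\
&\ll\int|F|\,d\mu_Z\ \ll\ \kappa^tr_j^s.
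\end{align*}
As $\mu(E)\geq\frac12$, we conclude that
\[
|\mu(f_j)|\ll\rho^s\,2^{js}\bigl(2^{-j\sigma(1-\epsilon)}+2^{-j\epsilon N}\bigr).
\]
The sum over $j$ is $O(\rho^s)$. This proves \eqref{scaleform}, say with a constant $C_1\geq1$.

If $V\geq C_1\vol X$, choose $\rho$ so that $C_1\rho^{\dim H-\dim G}\vol X=V$. Then $\vol Z\leq V$, and the first assertion of Theorem \ref{main} follows. For smaller $V$, take $Z=X$. \qed

\subsection{Proof of Theorem \ref{exact}.}
For the upper bound we may assume that $\rho=2C_1\varrho(Y)\leq1$. If the orbit $Z$ in \eqref{scaleform} were not $X$, we would have
\[
(\vol X/\vol Z)^{1/\codim Z}\geq\rho/C_1=2\varrho(Y),
\]
which is impossible. So $Z=X$, and $d_s(\mu_Y,\mu_X)\ll\varrho(Y)^s$.

For the lower bound, let $Z=xS\neq X$ be an intermediate orbit, and let $r\leq1$. For $z\in ZB_{2r}$ we have $(\mu_Z)_z(B_{3r})\geq\vol B_r^S/\vol Z$. By \eqref{unfold},
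\[
\vol(ZB_{2r})\ll r^{\codim Z}\vol Z.
\]
Take for $r$ a small constant multiple of $\min\{1,(\vol X/\vol Z)^{1/\codim Z}\}$, so that $\mu_X(ZB_{2r})\leq\frac12$. Let $f$ be the convolution of the indicator function of $ZB_r$ with a smooth bump function of integral $1$ on $B_r$. Then $f=1$ on $Y$, while $\mu_X(f)\leq\frac12$ and $\|f\|_s\ll r^{-s}$. Hence $d_s(\mu_Y,\mu_X)\gg r^s$. Now take the supremum over $Z$. \qed

\section{Two examples: proof of Proposition \ref{counter}.}\label{examples}

We identify $\SL_n(\Z)\backslash\SL_n(\R)$ with the space of unimodular lattices. For small $\epsilon$, the lattices with a nonzero vector of length at most $\epsilon$ have measure $\asymp\epsilon^n$ \cite[\S7]{KM}. Smoothing the indicator function of this set at unit scale gives a function with $\|\cdot\|_s\ll1$, and changes $\epsilon$ only by a bounded factor. Below, $\ell$ is a large prime.

\subsection{Hecke correspondences.}
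Take $\Gamma=\SL_n(\Z)^2$. Let $Y$ be the set of pairs $(\Delta,\ell^{-1/n}\Delta')$ with $\Delta'\subset\Delta$ of index $\ell$. This is an orbit of the diagonal subgroup, of volume $\asymp\ell^{n-1}$. The diagonal is a maximal connected subgroup, so $\varrho(Y)\asymp\ell^{-1/(n+1)}$.

Let $f_1\geq0$ be a fixed bump function, supported on lattices with no nonzero vector shorter than $\frac12$. Let $f_2$ be a smoothed indicator function as above, supported on lattices that have a nonzero vector shorter than $\frac12\ell^{-1/n}$, and of mean $\gg1/\ell$. Then $f_1\otimes f_2$ vanishes on $Y$. So $d_s(\mu_Y,\mu_X)\gg1/\ell$ for every $s$, which proves (1).

\subsection{Binary cubic forms.}
Take $\Gamma=\SL_4(\Z)$, and let $H=\SL_2(\R)$ act on $\R^4=\mathrm{Sym}^3\R^2$. Identify linear forms on $\mathbb F_\ell^4$ with binary cubics, and choose one, $\xi$, with distinct roots. Let $\Delta\subset\Z^4$ be its kernel, and let $Y$ be the $H$-orbit of $\ell^{-1/4}\Delta$.

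\emph{The volume of $Y$.} Suppose that $h\in\SL_2(\R)$ stabilizes $\Delta$. Then $\ell\,\mathrm{Sym}^3h$ is integral. So $h$ is a scalar multiple of a rational matrix. The square and the cube of the scalar are rational, so $h$ is rational. The cubes of its entries lie in $\ell^{-1}\Z$, so $h\in\SL_2(\Z)$. The line through $\xi$ has stabilizer of order at most $12$ in $\SL_2(\mathbb F_\ell)$. Therefore $\vol Y\asymp\ell^3$.

\emph{Intermediate orbits.} The $H$-module $\mathfrak{sl}_4$ is a sum of irreducibles of dimensions $3,5,7$. The first and last span $\mathfrak{sp}_4$, which the second generates under brackets. So the only connected group strictly between $H$ and $G$ is $S=\mathrm{Sp}(\omega)$, where $\omega$ is an invariant integral symplectic form. This form is unimodular at $\ell$.

Let $\Gamma'$ be the stabilizer of $\Delta$ in $S$. It permutes the lattices that contain $\Delta$ with index $\ell$ and on which $\omega$ is integral. There are at most $\ell+1$ of these, and $\Z^4$ is one. So $\Gamma'\cap\Gamma$ has index at most $\ell+1$ in $\Gamma'$. Its index in $S\cap\Gamma$ is $|\mathbb P^3(\mathbb F_\ell)|$, by strong approximation. The $S$-orbit thus has volume $\gg\ell^2$. The codimensions of $H$ and $S$ are $12$ and $5$, so
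\[
\varrho(Y)\asymp\ell^{-1/4}.
\]

\emph{Excess mass in the cusp.} The orbit $Y$ covers $\SL_2(\Z)\backslash\SL_2(\R)$. The points lying over height at least $y$ in the modular surface have measure $\gg1/y$. At such a point $h$, the dual of $\Z^4h$ has a nonzero vector of length $\ll y^{-3/2}$. So the dual of $\ell^{-1/4}\Delta h$ has one of length $\ll\ell^{1/4}y^{-3/2}$.

Take $y=T\ell^{1/5}$, so that this length is $O(T^{-3/2}\ell^{-1/20})$. Let $f$ be a smoothed indicator function, equal to $1$ on the lattices whose dual has so short a vector. Then
\[
\mu_Y(f)\gg T^{-1}\ell^{-1/5},\qquad\mu_X(f)\ll T^{-6}\ell^{-1/5}.
\]
For a large fixed $T$, this gives $d_s(\mu_Y,\mu_X)\gg\ell^{-1/5}\asymp\varrho(Y)^{4/5}$ for every $s$. This proves (2). \qed

\end{document}
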